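# Buy-at-Bulk and Length-Constrained Network Design under Many Failures

Claude

*Autonomous unpublished manuscript*

## Abstract

In buy-at-bulk network design with protection, each demand must be routed on $k$ disjoint paths, and capacity is priced with economies of scale. For edge-disjoint paths, arbitrary pairs and nonuniform costs, we give an $O(k^2\log^6 n\,\log(nD))$-approximation, where $D$ is the ratio of the largest demand to the smallest. A polylogarithmic ratio was open for every $k\ge3$, even with unit demands and uniform costs. We also give the first polylogarithmic bicriteria approximations for multicommodity hop-constrained survivable and fault-tolerant network design with $k\ge3$. For vertex-disjoint paths to a single sink, we give an $O(k^4\log n\,\log(nD))$-approximation. The single-sink algorithm builds on the sample-and-merge scheme of Hershkowitz and Huang.

## 1. Introduction

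Let $G=(V,E)$ be an undirected loopless multigraph with costs $c_e\ge0$ and lengths $\ell_e\ge0$. We are given pairs $(s_i,t_i)$ with integer requirements $1\le k_i\le k$. Let $n\ge2$ bound the numbers of vertices, edges and pairs; we may assume $k\le n$. We write $a(X)=\sum_{e\in X}a_e$, and $\partial S$ denotes the set of edges with exactly one end in $S$.

We study three problems.

- **Protected buy-at-bulk.** Pair $i$ has demand $d_i>0$. Choose $k_i$ edge-disjoint $s_i$–$t_i$ paths for each $i$, with edge set $H_i$, to minimize $c(\bigcup_iH_i)+\sum_i d_i\,\ell(H_i)$. Put $D=\max_i d_i/\min_i d_i$.
- **Length-constrained survivable design.** Given $h>0$, find a cheapest $H\subseteq E$ in which each pair $i$ has $k_i$ edge-disjoint paths, each of length at most $h$.
- **Length-constrained fault-tolerant design.** Given $h>0$, find a cheapest $H\subseteq E$ such that $H\setminus F$ has an $s_i$–$t_i$ path of length at most $h$ whenever $F\subseteq E$ and $|F|<k_i$.

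The first objective is the standard two-cost form of nonuniform buy-at-bulk. It captures monotone subadditive edge costs up to a constant factor [CHKS10]. The other two problems are called hop-constrained when $\ell\equiv1$. For them, an $(a,b)$-approximation has cost at most $a\cdot\mathrm{OPT}$ and meets the length bound $bh$.

### Previous results

For buy-at-bulk with $k=1$, polylogarithmic ratios go back to Chekuri, Hajiaghayi, Kortsarz and Salavatipour [CHKS10]. They were recently improved by Gholami and Hajiaghayi [GH26]. Andrews [And04] proved $\Omega(\log^{1/2-\varepsilon}n)$ hardness.

Antonakopoulos, Chekuri, Shepherd and Zhang [ACSZ11] introduced protection and treated $k=2$ with one cable type. Gupta, Krishnaswamy and Ravi [GKR10] treated $k=2$ with uniform costs. Chekuri and Jain [CJ26] recently obtained a polylogarithmic ratio for protected buy-at-bulk; to our knowledge, their result concerns two disjoint paths.

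For fixed $k\ge3$ and nonuniform costs, the best bound we know is the $2^{O(\sqrt{\log n})}$ ratio of Chekuri and Korula [CK08], for unit demands and vertex-disjoint paths to a single sink. Chekuri and Jain [CJ24] call a polylogarithmic ratio for $k\ge3$ an important open problem even for uniform costs.

The paper [CJ24] also leaves hop-constrained survivable design open. For fault-tolerant design it handles a single source with fixed $k$, and arbitrary pairs only when $k=2$. Filtser and Zuzic [FZ26] improved both cases. Their single-source guarantee is $(\tilde O(k^3\log^5n),\tilde O(k^k\log^2n))$.

### New results

All algorithms are randomized and succeed with high probability. The ratios hold against the natural flow LPs.

**Theorem 1.** For arbitrary pairs and every $k$:

- (a) Protected buy-at-bulk has a polynomial-time $O(k^2\log^6n\,\log(nD))$-approximation.
- (b) Length-constrained survivable design has a polynomial-time $(O(k^2\log^7n),O(k^2\log^6n))$-approximation.
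- (c) Length-constrained fault-tolerant design has an $(O(k^2\log^7n),O(\log^5n))$-approximation, in time polynomial in $n^k$ and the input size.

**Theorem 2.** Suppose all pairs share a sink and the paths of each pair must also be internally vertex-disjoint. Then protected buy-at-bulk has a polynomial-time $O(k^4\log n\,\log(nD))$-approximation.

Theorem 1 follows from one rounding theorem. A *flow* $f$ is a nonnegative combination of simple $s$–$t$ paths. We write $f_e$ for the total weight of its paths through $e$, and call $\ell\cdot f$ its length. Let $\mu_x(s,t,q,F)$ be the least length of an $s$–$t$ flow of value $q$ that satisfies $f\le x$ and avoids the edge set $F$.

**Theorem 3.** Given $x\in[0,1]^E$, $k$, and $0<L_{\min}\le L_{\max}$, one can sample in polynomial time a set $H\subseteq E$ with
$$\Pr[e\in H]\le O\big(k^2\log^6n\,\log(nL_{\max}/L_{\min})\big)\,x_e\qquad(e\in E).$$
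With probability at least $1-n^{-2}$, the following holds simultaneously for all $s\ne t$, integers $q\ge1$ and sets $F$ with $q+|F|\le k$ and $\mu:=\mu_x(s,t,q,F)\le L_{\max}$.

> $H\setminus F$ contains $q$ edge-disjoint $s$–$t$ paths of total length $O(k\log^6n)\max(\mu,L_{\min})$. For $q=1$, the factor is $O(\log^5n)$.

### The approach

Hershkowitz and Huang [HH24] build a length-constrained spanning tree by repeatedly thinning a random set of representatives. Each representative that drops out buys a cheap, short path to a survivor, and each level is charged separately to the optimum. Because only representatives are joined, lengths add across levels instead of multiplying.

Section 5 runs their algorithm with $k$-fans in place of paths. Section 2 builds a similarly shaped hierarchy on clusters and chooses the merging paths to have low congestion. That construction uses mixed metrics [HHZ21], random-order partitions [CKR04], and Räcke's passage from cost to congestion [Räc08]. It is a variant of the hop-constrained routers of [GHZ21].

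The main new step, in Section 3, is to preserve *exact* connectivity together with length. As in [CLLZ22], we cap the LP values so that rerouting puts little flow on any one edge. That method moves freely inside components of large LP edges. Such components may be very long, which is an obstacle met in [CJ24].

We instead let each pair keep only the edges on which its own flow is large. The rest of its flow splits into segments, and each segment is rerouted at its own length scale. A segment may carry too little flow to pay for a detour. However, any cluster separating its ends is crossed by a substantial part of the pair's whole flow, and this pays instead.

## 2. Sampling a merge hierarchy

Put $J=\lceil\log_2(8n^2)\rceil$. A *hierarchy of scale $h$* consists of the following.

- Partitions $\mathcal P_0,\dots,\mathcal P_J$ of $V$, each refining the next, where $\mathcal P_0$ consists of singletons. A *cluster* is a part of some $\mathcal P_j$ with $j<J$. Parts on different levels count as different clusters. The *parent* of a cluster is the part containing it on the next level.
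- A *representative* vertex in every part.
- For every cluster $S$, a path $\operatorname{link}(S)$ in $G$ of length at most $2h$, from the representative of $S$ to that of its parent.
- A set $Z$ of *broken* edges, which includes all edges between different parts of $\mathcal P_J$.

Given capacities $y$, define
$$u(S)=y(\partial S\setminus Z),\qquad \operatorname{load}(e)=\sum_{S:\ e\in\operatorname{link}(S)}u(S).$$

**Lemma 4.** There is an integer $\alpha=O(\log^2n)$, depending only on $n$, with the following property. For every $h>0$ and every positive $y$ with $y(E)\le8n^2\min_e y_e$, one can sample in polynomial time a hierarchy of scale $h$ such that, for all $e$,
$$\Pr[e\in Z]\le\alpha\,\ell_e/h,\qquad \mathbb E[\operatorname{load}(e)]\le\alpha\,y_e.$$

*Proof.* Put $\lambda=1+\ln n$ and $\alpha_0=16J\lambda$.

**Step 1: fixed prices.** Let $p_e>0$ be arbitrary prices. Put $P=p\cdot y$ and $r_j=2^jP/y(E)$. Then $r_J\ge P/\min_e y_e\ge p(E)$. Define edge weights
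$$\omega_j(e)=\max(\ell_e/h,\ p_e/r_j)\quad(1\le j<J),\qquad \omega_J(e)=\ell_e/h.$$

Choose a uniformly random order of $V$ and an independent uniform $\theta\in[0,1]$. For $1\le j\le J$, assign each vertex to the first vertex in the order within $\omega_j$-distance $\theta$ of it. This defines a partition $\mathcal C_j$.

An edge $e=ab$ is separated by $\mathcal C_j$ with probability at most $\lambda\omega_j(e)$. To see this, list the vertices by increasing distance from $\{a,b\}$. If $a$ and $b$ are separated, the first vertex in the random order that is within $\theta$ of either is within $\theta$ of exactly one. For the $i$th listed vertex to play this role, $\theta$ must lie in an interval of length at most $\omega_j(e)$, and that vertex must precede the $i-1$ vertices listed before it. This has probability at most $\omega_j(e)/i$. Sum over $i$.

For $j\ge1$, let $\mathcal P_j$ be the common refinement of $\mathcal C_j,\dots,\mathcal C_J$. Represent each part by its first vertex in the order, so the sets of representatives are nested. For $S\in\mathcal P_j$ with $j<J$, let $\operatorname{link}(S)$ be a simple $\omega_{j+1}$-shortest path between the two required representatives.

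Both ends of this link lie in one part of $\mathcal C_{j+1}$, so its $\omega_{j+1}$-weight is at most 2. Hence its length is at most $2h$ and its price is at most $2r_{j+1}$. For $j+1=J$, the price bound follows from $r_J\ge p(E)$.

Declare $e$ broken if it is separated by some $\mathcal C_j$ with $\omega_j(e)=\ell_e/h$. This includes every edge separated by $\mathcal P_J=\mathcal C_J$, and
$$\Pr[e\in Z]\le J\lambda\,\ell_e/h.\tag{1}$$

Let $1\le j<J$. An unbroken edge separated by $\mathcal P_j$ is separated by some $\mathcal C_{j'}$ with $j\le j'<J$ and $\omega_{j'}(e)=p_e/r_{j'}$. This has probability at most $2\lambda p_e/r_j$. Therefore
$$\mathbb E\sum_{S\in\mathcal P_j}u(S)\le4\lambda P/r_j.$$
Links on this level have price at most $4r_j$, so the level contributes at most $16\lambda P$ to $\mathbb E[p\cdot\operatorname{load}]$. Level 0 contributes at most $2y(E)\cdot2r_1=8P$. Thus
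$$\mathbb E[p\cdot\operatorname{load}]\le\alpha_0\,(p\cdot y).\tag{2}$$

**Step 2: multiplicative weights.** Put $W=16Jn^2$. Every hierarchy satisfies $\operatorname{load}(e)\le2Jy(E)\le Wy_e$.

Start with $\psi_e=1$ for all $e$, and repeat the following $W$ times. Run Step 1 with prices $p_e=\psi_e/y_e$, and multiply each $\psi_e$ by $1+\operatorname{load}(e)/(Wy_e)$. Output one of the $W$ hierarchies uniformly at random.

Inequality (1) holds for the output because it holds for all prices. By (2), each iteration multiplies $\psi(E)$ by at most $1+\alpha_0/W$ in conditional expectation. So at the end $\mathbb E\psi_e\le n\exp(\alpha_0)$.

Let $X_e$ be the average of $\operatorname{load}(e)/y_e$ over the iterations. Since $1+z\ge2^z$ on $[0,1]$, we have $\psi_e\ge2^{X_e}$. Jensen's inequality gives $\mathbb EX_e\le\log_2n+2\alpha_0$. Take $\alpha=\lceil\log_2n+2\alpha_0\rceil$. ∎

## 3. Proof of the rounding theorem

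### 3.1 The algorithm and its cost

For $L>0$, let $\mathcal H(L)$ be the set of integer powers of two in $[L/(2n),\,400J\alpha L]$. Its smallest member is at most $L/n$, and its largest is at least $200J\alpha L$. Its size is at most
$$\Lambda=1+\lceil\log_2(800nJ\alpha)\rceil=O(\log n).$$
Set
$$\eta=\frac1{32k\Lambda\alpha},\qquad R=\lceil(4k+5)\log_2n\rceil.$$

1. Delete all edges with $x_e<1/(8n)$. On the remaining edges put $y_e=\min(x_e,\eta)$.
2. Buy every edge with $x_e\ge\eta$.
3. Perform $R$ independent rounds. In each round, for every power of two $h\in[L_{\min}/(2n),\,400J\alpha L_{\max}]$, sample a hierarchy of scale $h$ by Lemma 4. Call a cluster *thick* if $u(S)\ge\eta/2$, and *thin* otherwise. Buy the links of all thick clusters.

Let $H$ be the set of bought edges. Any two values of $y$ are within a factor $8n$, so Lemma 4 applies. Deleted edges are regarded as having load zero.

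If a hierarchy buys $e$, then $\operatorname{load}(e)\ge\eta/2$. By Markov's inequality this has probability at most $2\alpha x_e/\eta=O(k\log^5n)\,x_e$. There are $R=O(k\log n)$ rounds and $O(\log(nL_{\max}/L_{\min}))$ scales. This proves the bound on $\Pr[e\in H]$.

### 3.2 Segments

Fix $s,t,q,F$ as in Theorem 3, and put $L=\max(\mu,L_{\min})$. Fix a flow attaining $\mu$, and discard its paths that use deleted edges. The remaining flow $f$ has value at least $q-1/8$ and length at most $L$. It avoids $F$ and satisfies $f\le x$.

Let $B=\{e:f_e\ge\eta\}$. Then
$$B\subseteq H,\qquad y_e=\eta\ \ (e\in B),\qquad f_e\le y_e\ \ (e\notin B).\tag{3}$$
Call $s$, $t$ and the ends of the edges of $B$ *anchors*.

A *segment* is a maximal subpath of a flow path that has at least one edge and no edge of $B$. It inherits the weight of its flow path. Its two ends are anchors. Segments of one flow path are edge-disjoint, so all segments together weigh at most $f(E)\le n$.

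A hierarchy *serves* a segment if the segment has no broken edge and every cluster containing exactly one of its ends is thick.

**Lemma 5.** In any hierarchy, the unserved segments weigh at most $3Jf(Z)$. For a sampled hierarchy of scale $h$, their expected weight is therefore at most $3J\alpha L/h$.

*Proof.* Suppose a set $S$ separates two anchors. Then it separates $s$ from some anchor $a$. Flow paths of total weight at least $\eta$ visit $a$, and all of them start at $s$. Hence $f(\partial S)\ge\eta$.

Let $\mathcal T$ be the family of thin clusters that separate two anchors. For $S\in\mathcal T$, the set $\partial S\setminus Z$ contains no edge of $B$, since one such edge would make $S$ thick. By (3),
$$f(\partial S\setminus Z)\le u(S)<\eta/2.$$
Since $f(\partial S)\ge\eta$, it follows that $f(\partial S\setminus Z)\le f(\partial S\cap Z)$.

Segments containing a broken edge weigh at most $f(Z)$. Every other unserved segment contains an edge of $\partial S\setminus Z$ for some $S\in\mathcal T$. These segments weigh at most
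$$\sum_{S\in\mathcal T}f(\partial S\setminus Z)\le\sum_{S\in\mathcal T}f(\partial S\cap Z)\le2Jf(Z),$$
because an edge leaves at most two clusters on each of $J$ levels. Finally, Lemma 4 gives $\mathbb Ef(Z)\le\alpha(\ell\cdot f)/h\le\alpha L/h$. ∎

A served segment has no broken edge, so its ends lie in one part of $\mathcal P_J$. The links of the clusters containing exactly one end therefore form a walk between the two ends. Call this walk the segment's *detour*. It lies in $H$ and has length at most $4Jh$.

If the detour uses the link of $S$, the segment contains an edge of $\partial S\setminus(Z\cup B)$. By (3), such segments weigh at most $u(S)$ in total. Consequently, in each hierarchy,
$$\text{the served segments whose detours contain }e\text{ weigh at most }\operatorname{load}(e).\tag{4}$$

### 3.3 One round

Assign each segment to the smallest scale in $\mathcal H(L)$ whose hierarchy in this round serves it, and use its detour at that scale. A segment served at none of these scales is *lost*. Let $Y$ be the sum, over assigned segments, of weight times detour length.

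The smallest scale contributes at most $4J(L/n)\cdot n=4JL$ to $Y$. A segment assigned to any larger scale $h$ was unserved at scale $h/2$. By Lemma 5,
$$\mathbb EY\le4JL+\sum_{h\in\mathcal H(L)}4Jh\cdot\frac{3J\alpha L}{h/2}\le\beta L,\qquad\beta:=28\Lambda J^2\alpha=O(\log^5n).$$

Fix $Q\subseteq E$ with $|Q|\le q-1$. Write $\operatorname{load}_h$ for the load at scale $h$. Call the round *good for $Q$* if:

- **(G1)** $Y\le8\beta L$;
- **(G2)** the lost segments weigh at most $1/8$;
- **(G3)** $\sum_{h\in\mathcal H(L)}\sum_{e\in Q\cup F}\operatorname{load}_h(e)\le1/4$.

Lemma 5 at the largest scale bounds the expected lost weight by $3/200<1/64$. The sum in (G3) has expectation at most $\Lambda k\alpha\eta=1/32$. By Markov's inequality, each condition fails with probability at most $1/8$. So the round is good for $Q$ with probability at least $5/8$.

Take every flow path with no lost segment, and replace its segments by their detours. This gives weighted $s$–$t$ walks in $H$. Keep the walks that avoid $F$, and let $g_e$ be the total weight of kept walks containing $e$. Neither $g$ nor (G1) depends on $Q$. Under (G1),
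$$\ell\cdot g\le\ell\cdot f+Y\le9\beta L.\tag{5}$$

A walk meets $Q\cup F$ only if its original flow path meets $Q$, or one of its detours meets $Q\cup F$. Walks of the first kind weigh at most $f(Q)\le|Q|$. Under (G3), walks of the second kind weigh at most $1/4$, by (4). So in a round good for $Q$, the kept walks avoiding $Q$ weigh at least
$$\Big(q-\frac18\Big)-\frac18-|Q|-\frac14\ \ge\ \frac{q-|Q|}2.\tag{6}$$

### 3.4 Combining the rounds

There are at most $n^3(n+1)^{2k}\le n^{4k+3}$ tuples $(s,t,q,F,Q)$. Each has no good round with probability at most $2^{-R}$. Thus, with probability at least $1-n^{-2}$, every tuple has a good round. Assume this holds.

If $q=1$, take a round good for $Q=\emptyset$. By (5) and (6), the edge set of some kept walk has length at most $18\beta L$. This is the claimed bound.

For general $q$, let $g^{(r)}$ be the vector $g$ of round $r$, and define
$$z_e=\min\Big(1,\ 2\sum_{r\text{ satisfying (G1)}}g^{(r)}_e\Big).$$
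The support of $z$ lies in $H\setminus F$, and $\ell\cdot z\le18R\beta L$ by (5).

We claim that $z(\partial U)\ge q$ for every $U$ separating $s$ from $t$. Let $Q=\{e\in\partial U:z_e=1\}$. If $|Q|\ge q$, the claim holds. Otherwise take a round $r$ good for $Q$. Each of its kept walks that avoids $Q$ contains an edge of $\partial U\setminus Q$. On these edges $z_e<1$, so $z_e\ge2g_e^{(r)}$. By (6),
$$z(\partial U)\ge|Q|+2\cdot\frac{q-|Q|}2=q.$$

By max-flow min-cut, $z$ supports a flow of value $q$, and its length is at most $\ell\cdot z$. This flow is feasible for unit capacities on $H\setminus F$. By integrality of minimum-cost flow, $H\setminus F$ contains $q$ edge-disjoint $s$–$t$ paths of total length at most $18R\beta L=O(k\log^6n)L$. This proves Theorem 3. ∎

## 4. Proof of Theorem 1

All LPs below are written with the usual arc-flow variables. In each case, Markov's inequality gives the stated cost and length bounds together with constant probability. We repeat $O(\log n)$ times and keep the best valid output.

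**(a)** Solve
$$\min\ c\cdot x+\sum_i d_i\,(\ell\cdot f_i)\quad\text{subject to}\quad f_i\text{ is an }s_i\text{–}t_i\text{ flow of value }k_i,\quad f_i\le x\le1.\tag{7}$$
Its value $C$ is at most $\mathrm{OPT}$. If $C=0$, integral flows in the supports of the $f_i$ give a solution of value zero. Otherwise put
$$L_i=\max\Big(\ell\cdot f_i,\ \frac{C}{nd_i}\Big).$$
Then
$$\sum_i d_iL_i\le2C,\qquad \frac{C}{n\max_j d_j}\le L_i\le\frac{C}{\min_j d_j}.\tag{8}$$

Apply Theorem 3 to this interval, whose endpoints have ratio $nD$. Route each pair by a minimum-length integral flow in $H$. The expected fixed cost is $O(k^2\log^6n\,\log(nD))\,C$. By (8), the routing cost is $O(k\log^6n)\,C$.

**(b)** Minimize $c\cdot x$ subject to the constraints of (7) and $\ell\cdot f_i\le kh$. This is a relaxation. Apply Theorem 3 with $L_{\min}=L_{\max}=kh$. Each pair gets $k_i$ edge-disjoint paths of total length $O(k^2\log^6n)\,h$.

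**(c)** Minimize $c\cdot x$ over $x\in[0,1]^E$, requiring for each $i$ and each $F$ with $|F|<k_i$ a unit $s_i$–$t_i$ flow that is at most $x$, avoids $F$, and has length at most $h$. This relaxation has $n^{O(k)}$ variables and constraints. Apply Theorem 3 with $L_{\min}=L_{\max}=h$ and $q=1$. ∎

## 5. Vertex-disjoint paths to one sink

Let $r$ be the sink. For now, all requirements equal $k$.

A *$k$-flow of $t$* is a $t$–$r$ flow of value $k$ that puts at most one unit on each edge and on each vertex other than $t$ and $r$. For $X\subseteq V\setminus\{t,r\}$, a *fan from $t$ to $X$* consists of $k$ paths from $t$, each ending in $X\cup\{r\}$, that pairwise share no edge and no vertex other than $t$ and $r$. A minimum-weight fan can be found by minimum-cost flow.

### 5.1 Charging one level

The next lemma replaces the Euler-tour charging of [HH24]. Related bounds against an integral solution appear in [CK08, ChK08]. We need one against a fractional solution.

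**Lemma 6.** Let $A\subseteq V\setminus\{r\}$ and $x'\in[0,1]^E$. Suppose each $t\in A$ has a $k$-flow $f_t\le x'$. For edge weights $w\ge0$, let $\varphi_t$ be the minimum weight of a fan from $t$ to $A\setminus\{t\}$. Then
$$\sum_{t\in A}\varphi_t\le16k^2\,(w\cdot x').$$

*Proof.* Call edges and vertices *elements*, and give vertices $w$-weight zero.

**Dual solutions.** Let $\varphi_t(v)$ be the minimum weight of a flow of value $v$ from $t$ to $(A\setminus\{t\})\cup\{r\}$, with unit capacity on every element other than $t$ and $r$. Flow ending at a vertex counts against that vertex's capacity. The flow $f_t$ shows that $v=k$ is feasible.

By minimum-cost flow theory, $\varphi_t(\cdot)$ is nondecreasing, convex and linear between consecutive integers, and $\varphi_t(k)=\varphi_t$. Put $\rho_t=\varphi_t(k)-\varphi_t(k-1)\in[0,\varphi_t]$. Then $v=k$ maximizes $\rho_tv-\varphi_t(v)$. LP duality for this maximization gives penalties $z_t\ge0$ on elements, zero on $t$ and $r$, such that
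$$\sum_a z_t(a)=k\rho_t-\varphi_t\le k\varphi_t,\qquad w(P)+z_t(P)\ge\rho_t\tag{9}$$
for every path $P$ from $t$ to $(A\setminus\{t\})\cup\{r\}$.

**Potentials.** A *half-edge* is a pair $(v,e)$ with $v$ an end of $e$. It belongs to both $v$ and $e$. Join any two half-edges of a common element $a$ by a connection of length $w(a)+z_t(a)$. Let $\operatorname{dist}_t$ be the resulting distance from the half-edges of $t$, and put $\pi_t=(\rho_t-\operatorname{dist}_t)_+$.

Write $\operatorname{osc}_a$ for the maximum minus the minimum of a function over the half-edges of $a$. By construction and (9):

- $\operatorname{osc}_a\pi_t\le w(a)+z_t(a)$;
- $\pi_t=\rho_t$ on the half-edges of $t$, and $\pi_t=0$ on those of $r$;
- $\pi_t\le z_t(t')$ on the half-edges of each $t'\in A\setminus\{t\}$.

**Uncrossing.** Fix $U\subseteq A$. For $t\in U$, put
$$\sigma_t=\Big(\pi_t-\max_{t'\in U\setminus\{t\}}\pi_{t'}\Big)_+,$$
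where an empty maximum is zero. We claim that, for every element $a$,
$$\sum_{t\in U}\operatorname{osc}_a\sigma_t\le4w(a)+\sum_{t\in U}z_t(a).\tag{10}$$

This is clear if $|U|\le1$. Otherwise let $m_t$ and $M_t$ be the minimum and maximum of $\pi_t$ on $a$. Let index 1 maximize $m_t$, and let index 2 maximize $M_t$ among the other indices. On $a$ we have
$$0\le\sigma_t\le(M_t-m_1)_+\le M_t-m_t\quad(t\ne1),\qquad (m_1-M_2)_+\le\sigma_1\le M_1-m_2.$$
Thus $\operatorname{osc}_a\sigma_t\le\operatorname{osc}_a\pi_t$ for $t\ne1$, and
$$\operatorname{osc}_a\sigma_1+\operatorname{osc}_a\sigma_2\le M_1-m_2-(m_1-M_2)_++(M_2-m_1)_+=\operatorname{osc}_a\pi_1+\operatorname{osc}_a\pi_2.$$

For a vertex, summing gives (10). An edge has two half-edges, and at most one $\sigma_t$ is positive on each. So at most two indices besides 1 and 2 contribute, and (10) follows for edges too.

**Charging.** Along each path of $f_t$, the function $\sigma_t$ falls from at least $\rho_t-\sum_{t'\in U\setminus\{t\}}z_{t'}(t)$ to zero. Summing over these paths with their weights gives
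$$k\rho_t-k\sum_{t'\in U\setminus\{t\}}z_{t'}(t)\le\sum_{e\in E}x'_e\operatorname{osc}_e\sigma_t+\sum_{v\in V}\operatorname{osc}_v\sigma_t.$$
Sum over $t\in U$, and use (10), $x'\le1$ and (9):
$$\sum_{t\in U}\varphi_t\le4\,w\cdot x'+k\sum_{t,t'\in U,\ t\ne t'}z_{t'}(t).$$

Now put each member of $A$ in $U$ independently with probability $p=1/(2k^2)$. With $\Phi=\sum_{t\in A}\varphi_t$, taking expectations and using (9) gives
$$p\Phi\le4\,w\cdot x'+k^2p^2\Phi=4\,w\cdot x'+p\Phi/2.$$
Hence $\Phi\le16k^2\,w\cdot x'$. ∎

### 5.2 Sample and merge

**Lemma 7.** Let $C,L>0$ and $c\cdot x\le C$. Suppose each $t$ in a set $T\subseteq V\setminus\{r\}$ has a $k$-flow $f_t\le x$ of length at most $L$. In polynomial time one can sample a subgraph of expected cost $O(k^2\log n)\,C$ with the following property. With probability at least $1-n^{-2}$, it contains, for every $t\in T$, $k$ internally vertex-disjoint $t$–$r$ paths of total length $O(k^4\log n)\,L$.

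*Proof.* Start with the active set $A=T$. Perform $N=\lceil24k\ln n\rceil$ rounds, stopping early if $A$ becomes empty.

1. Put $w=c/C+\ell/(|A|L)$. For each $t\in A$, compute a minimum $w$-weight fan from $t$ to $A\setminus\{t\}$.
2. Sample each member of $A$ independently with probability $1-1/(2k)$.
3. An unsampled $t$ buys its fan and leaves $A$ if the fan has length at most $64k^2L$ and all of its paths end at sampled terminals or at $r$.

**Cost and progress.** Let $x'=\max_{t\in A}f_t$, coordinatewise. Then $c\cdot x'\le C$ and $\ell\cdot x'\le|A|L$, so $w\cdot x'\le2$. By Lemma 6, the computed fans have total cost at most $32k^2C$ and total length at most $32k^2|A|L$.

Each fan is bought with probability at most $1/(2k)$, so a round costs at most $16kC$ in expectation. At least half of the fans pass the length test. Each of these is bought with probability at least
$$\frac1{2k}\Big(1-\frac1{2k}\Big)^k\ge\frac1{4k}.$$
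Each round therefore multiplies $\mathbb E|A|$ by at most $1-1/(8k)$. The final active set is empty with probability at least $1-n^{-2}$.

**Length.** Following all branches of all fans could multiply the length by $k$ in every round. We avoid this by selecting a single new fan after each round.

Fix $t$. From the round in which $t$ leaves, we maintain a union $H_t$ of bought fans that contains a fan from $t$ to the current active set. Initially $H_t$ is the fan bought by $t$.

Suppose a later round changes $A$ to $A'$. Choose one fan from $t$ to $A$ inside $H_t$. At most $k$ of its ends leave in this round. Add the fans that they buy to $H_t$.

Let $Q$ be any set of fewer than $k$ elements, excluding $t$ and $r$. Some path of the chosen fan avoids $Q$; let $v$ be its end. If $v\notin A'\cup\{r\}$, some path of $v$'s fan also avoids $Q$, and it ends in $A'\cup\{r\}$. So $t$ reaches $A'\cup\{r\}$ in $H_t-Q$. By Menger's theorem, $H_t$ contains a fan from $t$ to $A'$.

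When the active set is empty, this fan consists of $k$ internally vertex-disjoint $t$–$r$ paths. The graph $H_t$ is a union of at most $kN$ bought fans. Its length is at most $kN\cdot64k^2L=O(k^4\log n)L$. ∎

**Proof of Theorem 2.** Solve (7), also requiring that each $f_i$ put at most one unit on each internal vertex. Define $C$ and $L_i$ as in Section 4; the case $C=0$ is handled as before.

Group the pairs by $k_i$ and $\lceil\log_2L_i\rceil$. By (8), there are $O(k\log(nD))$ groups, and at most $n$ are nonempty. Apply Lemma 7 to each nonempty group. All applications succeed with probability at least $1-1/n$.

The expected fixed cost is $O(k^3\log n\,\log(nD))\,C$. By (8), the routing cost is $O(k^4\log n)\,C$. Markov's inequality and repetition complete the proof. ∎

## 6. What remains open

We do not resolve the vertex-disjoint problem for arbitrary pairs with $k\ge3$. We also do not know whether the factor $\log D$, or the polynomial dependence on $k$, can be removed.
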